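\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Random Latin squares with external source]{Universality of local spectral statistics in random Latin squares with external source}
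\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Choose a Latin square of order $n$ uniformly at random, and form a matrix $M_n$ by replacing its symbols with bounded real numbers of mean zero and variance one. We study the singular values of $\frac{1}{\sqrt n}M_n$ plus an arbitrary bounded real deterministic matrix, and the eigenvalues of the corresponding symmetric model.

The entries of $M_n$ are subject to order $n^2$ hard constraints, and every row is determined by the others. We prove that the correlation functions nevertheless converge, at fixed energy in the bulk, to those of the Gaussian orthogonal ensemble. We also prove a local law down to the scale $n^{-1+\eps}$ and delocalization of the bulk eigenvectors. In particular, the singular values of a random Latin square, read as an integer matrix, have Wigner--Dyson statistics.

The proof rests on an exact representation of a random Latin square as a random external source plus a quasirandom family of independent $2\times2$ switches.
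\end{abstract}

\maketitle

\section{Introduction}

We first recall the universality problem for matrices with independent entries.

\subsection{Wigner matrices with external source}

Let $H$ be a random real symmetric $N\times N$ matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$. Near an energy $E$ where the eigenvalues have density $\rho$, the $k$-point correlation function is described by the quantities
\begin{equation}\label{eq:corr}
\Lambda_k(H,E,\rho;\varphi):=\E\sum_{\substack{i_1,\dots,i_k\\ \text{distinct}}}\varphi\big(N\rho(\lambda_{i_1}-E),\dots,N\rho(\lambda_{i_k}-E)\big),
\end{equation}
where $\varphi:\R^k\to\R$ is continuous and compactly supported.

The reference model is the Gaussian orthogonal ensemble (GOE). This is the symmetric matrix $\Gamma$ whose entries $\Gamma_{ij}$, $i\le j$, are independent centered Gaussians of variance $(1+\delta_{ij})/N$. For $H=\Gamma$, $|E|<2$ and $\rho=\frac1{2\pi}\sqrt{4-E^2}$, the quantity \eqref{eq:corr} has a limit $\Lambda_k^{\rm GOE}(\varphi)$ that does not depend on $E$. These limits are the correlation measures of the $\mathrm{Sine}_1$ process of unit intensity. The Wigner--Dyson--Mehta conjecture, now a theorem, asserts that the limits persist for independent non-Gaussian entries; see \cite{EY,TV}.

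Adding a deterministic matrix $D$, called an external source, changes the global law. Write $\la T\ra:=\frac1N\tr T$. For $t>0$ and $z$ in the upper half-plane $\C^+$, Pastur's equation \cite{P}
\begin{equation}\label{eq:pastur}
m=\big\la (D-z-tm)^{-1}\big\ra
\end{equation}
has a unique solution $m=m_{D,t}(z)$ in $\C^+$. It is the Stieltjes transform of a probability measure with a continuous density \cite{B}. For $t=1$ this measure takes the place of the semicircle law.

Bleher and Kuijlaars \cite{BK} found that, in the complex Gaussian case, a source with two eigenvalues leaves the local statistics unchanged. O'Rourke and Vu \cite{OV} extended this to Wigner matrices with four matching moments. They put forward the principle that local statistics survive changes of the model which destroy the global law. The restrictions on the moments and on the source were later removed \cite{LSSY,KY}, and universality at a fixed energy was obtained in \cite{LSY}.

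The hypothesis that remains is independence, and it has been weakened in several ways. The papers \cite{AEK,EKS} allow correlations that decay quickly, provided the covariance is bounded below by that of a multiple of the GOE. Polynomials in independent Wigner matrices are treated in \cite{GHW}. Random regular graphs, whose entries obey one linear constraint per row, are treated in \cite{BHKY,BH} for growing degree and in \cite{HHW,OAI} for fixed degree.

\subsection{Random Latin squares}

In this paper we consider a model with as many constraints as entries. A \emph{Latin square} of order $n$ is an $n\times n$ array $L=(L_{ab})$ in which each symbol of $[n]=\{1,\dots,n\}$ occurs once in each row and once in each column. Let $L$ be uniformly distributed.

Each entry of $L$, and indeed each row, is a function of the others. The cumulant estimates required in \cite{AEK,EKS} are not available. In a regular graph a positive proportion of the pairs of edges can be switched, whereas a prescribed $2\times2$ subarray of $L$ can almost never be changed.

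The smallest possible change takes place at an \emph{intercalate}, that is, a $2\times 2$ subarray containing only two symbols. \emph{Switching} the intercalate means exchanging these symbols in its four cells. McKay and Wanless \cite{MW} showed that most Latin squares have many intercalates, and Kwan, Sah and Sawhney \cite{KSS} showed that their number is typically $(1+o(1))n^2/4$. Kwan, Petrova and Sawhney \cite{KPS} re-randomized $L$ by switching a canonical family of disjoint intercalates, in order to study the parities of its rows. Their idea is our starting point.

To our knowledge, no local law or universality theorem has been proved for random Latin squares, with or without a source. We prove both. Our asymptotic notation is described in Section \ref{sec:notation}.

\section{Main Results}

We first assign numerical values to the symbols.

\begin{definition}[Condition {\bf C0}]
A function $f=f_n:[n]\to\R$ satisfies condition {\bf C0} if
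$$\sum_s f(s)=0,\qquad \sum_s f(s)^2=n,\qquad \max_s|f(s)|\le C_0$$
for a constant $C_0$. We then set $M_n:=(f(L_{ab}))_{a,b=1}^n$.
\end{definition}

One example is the affine normalization of $1,\dots,n$. Another is the normalized indicator of a fixed proportion of the symbols. We treat two models together:
\begin{align}
W_n&:=\frac{M_n+M_n^T}{\sqrt{2n}}+D_n, & N&:=n &&\text{(symmetric model)},\label{eq:sym}\\
W_n&:=\frac1{\sqrt n}\begin{pmatrix}0&M_n\\ M_n^T&0\end{pmatrix}+D_n, & N&:=2n &&\text{(bipartite model)}.\label{eq:bip}
\end{align}

\begin{definition}[Condition {\bf C1}]
The source $D_n$ satisfies condition {\bf C1} if it is a deterministic real symmetric $N\times N$ matrix with $\|D_n\|\le C_1$ for a constant $C_1$. In the bipartite model we also require its two diagonal $n\times n$ blocks to vanish.
\end{definition}

Thus the eigenvalues of \eqref{eq:bip} are plus and minus the singular values of $\frac1{\sqrt n}M_n+D_n'$, where $D_n'$ is any bounded real matrix.

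Let $I_1$ and $I_2$ be the projections of $\R^N$ onto the first $n$ and the last $n$ coordinates. Put $v_i:=n^{-1/2}I_i(1,\dots,1)^T$ and $\cV:=\operatorname{span}(v_1,v_2)$. The rows and columns of $M_n$ sum to zero, so $W_n=D_n$ on $\cV$. If $\cV$ contains an eigenvector of $D_n$, then $W_n$ has a deterministic eigenvalue, which must be avoided. Set
$$m_n:=m_{D_n,1},\qquad \rho_n(E):=\frac1\pi\lim_{\eta\searrow0}\Im m_n(E+\sqrt{-1}\eta).$$

\begin{definition}[Bulk]
For $c>0$, the \emph{$c$-bulk} is the set of $E\in\R$ such that $\rho_n(E)\ge c$ and $\|(D_n-E)v\|\ge c\|v\|$ for all $v\in\cV$. In the bipartite model we also require $|E|\ge c$.
\end{definition}

Our main result is the following.

\begin{theorem}[Universality of the correlation functions]\label{thm:main}
Assume conditions {\bf C0} and {\bf C1}, and let $W_n$ be given by \eqref{eq:sym} or \eqref{eq:bip}. Fix $c>0$, $k\ge1$, and a continuous compactly supported $\varphi:\R^k\to\R$. Then, uniformly for $E$ in the $c$-bulk,
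$$\Lambda_k(W_n,E,\rho_n(E);\varphi)\longrightarrow\Lambda_k^{\rm GOE}(\varphi)\qquad\text{as }n\to\infty.$$
\end{theorem}

There is no averaging over $E$ and no matching of moments beyond the second. The source need not be diagonal, and its spectral distribution need not converge. Taking $D_n=0$ and $f$ affine in \eqref{eq:bip} gives a statement about $L$ itself.

\begin{corollary}[Singular values of a Latin square]
Let $\sigma_1,\dots,\sigma_n$ be the singular values of a uniformly random Latin square with entries $1,\dots,n$, divided by $\sqrt{n(n^2-1)/12}$. For each $E\in(0,2)$, the correlation measures of the points
$$\frac n\pi\sqrt{4-E^2}\,(\sigma_i-E),\qquad 1\le i\le n,$$
converge to those of the $\mathrm{Sine}_1$ process.
\end{corollary}

Indeed, centering the entries only replaces the singular value belonging to the constant vectors by zero. On the way to Theorem \ref{thm:main} we prove the following.

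\begin{theorem}[Local law and delocalization]\label{thm:local}
Under the same assumptions, fix $c,\eps>0$. The following hold with overwhelming probability.
\begin{enumerate}[(a)]
\item Every interval $I$ in the $c$-bulk with $|I|\ge n^{-1+\eps}$ contains $(1+o(1))N\int_I\rho_n$ eigenvalues of $W_n$.
\item Every unit eigenvector $u$ of $W_n$ with eigenvalue in the $c$-bulk satisfies $\|u\|_\infty\le n^{-1/2+\eps}$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the symmetric model, let $D_n$ be diagonal with eigenvalues $\pm a$ of equal multiplicity, as in \cite{BK,OV}. Then $\|(D_n-E)v_1\|\ge a$, so both theorems apply wherever the density is positive. Our results concern the bulk only; we make no claim about the spectral edges.
\end{remark}

\subsection{Independent switches}

The main combinatorial step is a decomposition of $W_n$. A \emph{position} $k$ consists of two rows $\{a,a'\}$ and two columns $\{b,b'\}$, and so has four cells. Let $\cQ$ be the set of positions for which $a,a',b,b'$ are four distinct numbers. The \emph{indices} of $k$ are $a$, $a'$, $b+N-n$ and $b'+N-n$. We write $k\ni i$ if $i$ is one of them, and put
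$$p_k:=e_a-e_{a'},\qquad q_k:=e_{b+N-n}-e_{b'+N-n}.$$
A \emph{product function} on $\cQ$ is the average of $\phi_1(a)\phi_2(a')\phi_3(b)\phi_4(b')$ over the four ways of ordering the rows and the columns, where $\phi_i:[n]\to\{\pm1\}$. We write $\Av$ for the average over $\cQ$. The notation $X\lesssim Y$ means $|X|\le(\log n)^{O(1)}Y$. Throughout,
$$\tau:=(\log n)^{-6}.$$

\begin{definition}[Condition {\bf (A)}]
Let $S\subset\cQ$, and let $X_k=x_k(p_kq_k^T+q_kp_k^T)$ with $x_k\in\R$ for $k\in S$. Let $A$ be real symmetric. We say that $A$ and $(X_k)_{k\in S}$ satisfy condition {\bf (A)} if the following hold.
\begin{enumerate}[({A}1)]
\item No two members of $S$ share a cell, and $x_k=O(n^{-1/2})$. For $i\ne j$, the number of $k\in S$ having both $i$ and $j$ as indices is $\lesssim1$.
\item $\sum_{k\in S}x_k^2\phi(k)-\frac{\tau N}{8}\Av\phi\lesssim n^{3/4}$ for every product function $\phi$.
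\item $\sum_{k\in S,\,k\ni i}x_k^2\gtrsim1$ for every $i\in[N]$.
\item $\tr A^2=O(n)$, $A=D_n$ on $\cV$, and $\|Ay\|\lesssim\|y\|$ for $y\in D_n\cV$. In the bipartite model the diagonal blocks of $A$ vanish.
\end{enumerate}
\end{definition}

\begin{theorem}[Decomposition]\label{thm:decomp}
Assume conditions {\bf C0} and {\bf C1}. On an extension of the probability space there are a $\sigma$-field $\mathcal F$ and $\mathcal F$-measurable $A$, $S$, $(X_k)_{k\in S}$ such that
$$W_n=A+\sum_{k\in S}\xi_kX_k,$$
where, given $\mathcal F$, the $\xi_k$ are independent uniform signs. Condition {\bf (A)} holds with overwhelming probability.
\end{theorem}

The rest of the Latin square thus becomes a new external source $A$, about which we know very little. The noise is degenerate: most entries receive none, and the others move in groups of four. We therefore need a local law that tolerates both features.

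\subsection{Overview}

Section \ref{sec:tools} fixes notation and lists the results we quote. Section \ref{sec:switch} contains the switching estimates for Latin squares, and Section \ref{sec:decomp} proves Theorem \ref{thm:decomp}. Section \ref{sec:stab} collects deterministic facts about \eqref{eq:pastur} and the covariance of the switches. In Section \ref{sec:esd} we prove Theorem \ref{thm:local}. Section \ref{sec:compare} replaces a small part of the noise by a GOE matrix and proves Theorem \ref{thm:main}.

The three stages (a local law, a small Gaussian component, a comparison) follow the strategy described in \cite{EY}. Switchings were compared with Gaussian dynamics in \cite{BHKY}. Our local law uses random characteristics, as in \cite{vSW}; a different jump process was used for local laws in \cite{HK}.

\section{General tools and notation}\label{sec:tools}

\subsection{Notation}\label{sec:notation}

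Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$ for large $n$. We write $X=\tilde O(Y)$ for $X\lesssim Y$. Constants and implied exponents may depend on $C_0$, $C_1$ and other fixed parameters, and $c'$ denotes a positive constant that may change from line to line. An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-C})$ for every $C$. We abbreviate $\ell:=\log n$ and often drop the subscript $n$.

The operator, trace and Hilbert--Schmidt norms are $\|T\|$, $\|T\|_1$ and $\|T\|_2$, and $\|T\|_{\max}:=\max|T_{ij}|$. Let $\Pi$ be the orthogonal projection onto $\cV^\perp$, and put
$$\cB:=\{e_1,\dots,e_N,v_1,v_2\},\qquad J:=I_1-I_2,\qquad \kappa:=\sqrt{N/(2n^2)}.$$
In both models $\kappa$ is the factor multiplying $M_n$. In the symmetric model $J=0$. In both models $J$ anticommutes with $W$, $A$ and each $X_k$, and
\begin{equation}\label{eq:tensor}
I_1\otimes I_2+I_2\otimes I_1=\frac{2n^2}{N^2}(I\otimes I-J\otimes J).
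\end{equation}

By multilinearity, (A2) extends to complex $\phi_i$ with $|\phi_i|\le1$. We may also replace $\Av$ in (A2) by the expectation over independent uniform $a,a',b,b'$. For this distribution $p$ and $q$ are independent, and
\begin{equation}\label{eq:pp}
\E\,pp^T=\tfrac2n(I_1-v_1v_1^T),\qquad \E\,qq^T=\tfrac2n(I_2-v_2v_2^T).
\end{equation}

\subsection{Tools}

We use the inequalities of Azuma, McDiarmid and Freedman, the matrix Hoeffding inequality \cite{T}, and three standard facts about permutations.

\begin{lemma}\label{lem:perm}
Let $\pi$ be a uniform permutation of $[n]$.
\begin{enumerate}[(a)]
\item (Bernstein's inequality; \cite[Chapter 4]{BDR}.) If $f$ satisfies {\bf C0} and $y\in\R^n$, then $|\sum_bf(\pi(b))y_b|\le\ell^2\|y\|$ with overwhelming probability.
\item (Concentration from the spectral gap of random transpositions; \cite{DS}, \cite[Chapter 3]{Le}.) If $\frac1n\sum_{s,t}|h(\pi\circ(s\,t))-h(\pi)|^2\le v$ for every $\pi$, then $\P(|h-\E h|\ge x\sqrt v)\ll e^{-c'x}$.
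\item (Permanent bounds; \cite{vLW}.) A simple $d$-regular bipartite graph on $n+n$ vertices has between $n!(d/n)^n$ and $(d!)^{n/d}$ perfect matchings.
\end{enumerate}
\end{lemma}

The only universality result we quote is the following.

\begin{theorem}[Landon--Sosoe--Yau; {\cite[Theorem 2.2]{LSY}}]\label{thm:LSY}
Fix $c,\gamma>0$. Let $g\ge N^{-1}$, $h\le N^{-\gamma}$ and $N^\gamma g\le t\le N^{-\gamma}h^2$. Let $V$ be a deterministic real symmetric $N\times N$ matrix with $\|V\|\le N^{O(1)}$. Suppose that
$$c\le\Im\la(V-z)^{-1}\ra\le1/c\quad\text{whenever}\quad|\Re z-E|\le h,\quad g\le\Im z\le10.$$
Then for every $k$ and every smooth compactly supported $\varphi$,
$$\Lambda_k\big(V+\sqrt t\,\Gamma,E,\tfrac1\pi\Im m_{V,t}(E);\varphi\big)=\Lambda_k^{\rm GOE}(\varphi)+o(1).$$
\end{theorem}

\section{Switchings in Latin squares}\label{sec:switch}

In this section we show that, within a small block of $L$, the conditional law of an entry is uniform up to constant factors. Estimates of this kind are due to Allsop and Wanless \cite{AW} and Allsop and Morris \cite{AM}, and the moves we use go back to \cite{JM,CGW}. We include a proof of the conditional form that we need.

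For distinct rows $i,i'$, let $\mathsf G_{ii'}$ be the directed graph on the symbols with an edge $L_{ij}\to L_{i'j}$, labelled $j$, for each column $j$. It is a disjoint union of directed cycles. The other $n-2$ rows form a Latin rectangle. This rectangle determines the undirected graph, because edge $j$ joins the two symbols missing from its $j$th column. The completions of the rectangle correspond to the choices of a direction for each cycle.

\begin{lemma}[Reversal]\label{lem:rev}
Fix rows $i\ne i'$, a set $\cC$ of columns, and distinct $b,b'\in\cC$. Condition on the entries in the columns of $\cC$ outside rows $i,i'$. Suppose that edge $b$ shares no endpoint with another edge labelled in $\cC$. Then each of the four ways to direct the edges $b,b'$ has conditional probability at least $1/12$.
\end{lemma}

\begin{proof}
Give each rectangle consistent with the conditioning its conditional probability $w$, which is proportional to $2^{\#\text{cycles}}$. Fix the desired directions of $b$ and $b'$. Call a rectangle \emph{bad} if these edges lie on one cycle and the desired directions disagree along it. Any other rectangle gives the desired directions with probability at least $1/4$. So it suffices to prove $w(\text{bad})\le2w(\text{not bad})$.

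We use the following move. Let $j,j'$ be edges with four distinct endpoints. Regard each row $a$ of the rectangle as an arrow $L_{aj}\to L_{aj'}$. These arrows form cycles and two paths, each leading from an endpoint of $j'$ to an endpoint of $j$. Take the path containing the smallest of the four endpoints, and exchange the entries of columns $j,j'$ in its rows. The result is a Latin rectangle in which the edges $j,j'$ have traded one endpoint. This move is an involution.

Call an edge \emph{movable} if its label is not in $\cC$. In a bad rectangle, deleting $b$ and $b'$ from their cycle leaves two arcs. Let the first be the arc starting at the desired head of $b$. Suppose the arcs contain $h$ and $m-h$ movable edges. Both numbers are positive by hypothesis.

Apply the move to a movable edge $j$ in the first arc and a movable edge $j'$ in the second. It either separates $b$ from $b'$ or reverses their relative direction. The new rectangle is therefore not bad, and its weight is at least that of the old one. Send a fraction $1/(h(m-h))$ of the old weight along each such move.

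The new rectangle determines $m$. Given $h$, the pair $\{j,j'\}$, and hence the old rectangle, is determined by the rank of $j$ among the movable edges of the first arc. Indeed, the two pieces of that arc are intact and start at known endpoints of $b$ and $b'$, and they end at the two different new edges. In the same way $\{j,j'\}$ is determined by the rank of $j'$ in the second arc. So the weight received by a rectangle is at most its own weight times
$$\sum_{h=1}^{m-1}\frac{\min(h,m-h)}{h(m-h)}\le2.\qedhere$$
\end{proof}

\begin{proposition}[One entry in a block]\label{prop:entry}
There are absolute constants $\alpha_0,K>0$ such that the following holds for large $n$. Let $\cR$ and $\cC$ be sets of at most $\alpha_0n$ rows and columns, and let $(a,b)\in\cR\times\cC$. Condition on all other entries of $\cR\times\cC$. Call a symbol \emph{admissible} if it does not occur among the conditioned entries of row $a$ or column $b$. Then, for every admissible $s$, the conditional probability $p_s$ that $L_{ab}=s$ satisfies
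$$\frac1{Kn}\le p_s\le\frac Kn.$$
\end{proposition}

\begin{proof}
All probabilities are conditional. Assume at first only that $|\cR|,|\cC|\le n/10$. Fix distinct admissible symbols $s,t$. When $L_{ab}=s$, define $b',a',a''$ by
$$L_{ab'}=t,\qquad L_{a'b}=t,\qquad L_{a''b'}=s.$$
Then $b'\notin\cC$ and $a'\notin\cR$. Put $q_{st}:=\P(L_{ab}=s,\ a''=a')$. On this event we have an intercalate whose only cell in $\cR\times\cC$ is $(a,b)$. Switching it shows that $q_{st}=q_{ts}$.

Call a row $i\notin\cR\cup\{a'\}$ \emph{suitable} if edge $b$ of $\mathsf G_{a'i}$ meets no other edge labelled in $\cC\cup\{b'\}$. It meets edge $j$ only if $L_{ij}=t$ or $L_{ib}=L_{a'j}$, and each equation holds for at most one $i$. Hence at least $n/2$ rows are suitable. For fixed values of $a',b',i$, Lemma \ref{lem:rev} gives
\begin{multline*}
\P(L_{ab}=L_{a'b'}=s,\ L_{ab'}=L_{a'b}=t,\ i\text{ suitable})\\
\le12\,\P(L_{ab}=L_{ib'}=s,\ L_{ab'}=L_{a'b}=t).
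\end{multline*}
Summing over $a',b',i$ yields $q_{st}\le24p_s/n$. By symmetry, $q_{st}\le24p_t/n$ as well.

Next suppose that $L_{ab}=s$ and $a''\notin\cR\cup\{a'\}$. In $\mathsf G_{a'a''}$, edge $b$ starts at $t$ and edge $b'$ ends at $s$. There are two cases.
\begin{itemize}
\item If $s$ and $t$ lie on different cycles, reverse the cycle of $s$. This gives a square counted by $q_{st}$, and the map is at most $n$-to-one.
\item If they lie on one cycle, the directed path from $s$ to $t$ uses neither $b$ nor $b'$. Exchange rows $a',a''$ in the columns of this path. Also interchange $s$ and $t$ in the cells $(a,b)$, $(a,b')$, $(a',b)$, $(a'',b')$. The result is a Latin square with $t$ in cell $(a,b)$. From it we can read off $b',a',a''$ and the path, so the map is injective.
\end{itemize}
Neither operation changes the conditioned entries. Thus
\begin{equation}\label{eq:st}
\P(L_{ab}=s,\ a''\notin\cR)\le(n+1)q_{st}+p_t\le26p_t.
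\end{equation}

In a given square the map $t\mapsto a''$ is injective, so at least $n/2$ admissible $t\ne s$ have $a''\notin\cR$. Summing \eqref{eq:st} over $t$ gives $p_s\le52/n$.

For the lower bound, fix $t$ and sum \eqref{eq:st} over $s$. This gives $\P(L_{ab}\ne t,\ a''\notin\cR)\le26np_t$. On the event $L_{ab}\ne t$, condition further on $b'$ and on the entries of $\cR\times\{b'\}$. The upper bound for the block $\cR\times(\cC\cup\{b'\})$ shows that $a''\in\cR$ has probability at most $52|\cR|/n$. This is at most $1/2$ if $\alpha_0\le1/104$. Hence $(26n+1)p_t\ge1/2$.
\end{proof}

Call a Latin square \emph{sparse} if each cell, each pair of rows and each pair of columns belongs to at most $\ell^2$ intercalates. Call an intercalate \emph{useful} if its symbols $s,t$ satisfy $|f(s)-f(t)|\ge1$.

\begin{lemma}[Counting intercalates]\label{lem:count}
\begin{enumerate}[(a)]
\item With overwhelming probability, every square obtained from $L$ by at most four switches is sparse.
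\item For any $Q\subset\cQ$, with probability at least $1-\exp(-c'|Q|/n^2)$, at least $c'|Q|/n^2$ positions of $Q$ are useful intercalates.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Two distinct intercalates share at most one cell. There are at most $n^{2j}/j!$ choices of positions for $j$ intercalates through a cell of row $a$. Given their entries in row $a$, the other $2j$ entries are prescribed. By Proposition \ref{prop:entry}, such intercalates exist with probability at most $K^{2j}/j!$. The same count applies to a pair of rows or columns. Taking $j=\lceil\ell^2\rceil$ shows that $L$ is sparse with overwhelming probability. Each square is within four switches of only $n^{O(1)}$ others, which gives (a).

(b) Fix a small $\alpha\le\alpha_0$. By averaging, some block with $\lfloor\alpha n\rfloor$ rows and columns contains a subset $Q'\subset Q$ with $|Q'|\gg|Q|$. Let $Z$ count the useful intercalates in $Q'$, and let $Z_k\le Z$ count those that are disjoint from $k$.

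Fix $k\in Q'$ and condition on the rest of the block. Discard the at most $4\alpha n$ symbols that occur there in the rows and columns of $k$. Also discard each symbol which, placed in a cell of $k$, would form an intercalate with three conditioned cells. The cell and the second row determine that symbol, so at most $4\alpha n$ more are discarded.

By {\bf C0}, at least $n^2/(4C_0^2)$ pairs $(s,t)$ satisfy $|f(s)-f(t)|\ge1$. If $\alpha$ is small, $\gg n^2$ of these pairs survive. Any possible filling of $k$ can be turned into the intercalate on a surviving pair by eight admissible changes of one cell, passing through four unused symbols. By Proposition \ref{prop:entry}, each change alters the probability by a bounded factor. So each of these intercalates has conditional probability $\gg n^{-4}$.

It follows that, with conditional probability $\gg n^{-2}$, the position $k$ is a useful intercalate and $Z=Z_k+1$. For $0\le\theta\le1$ we obtain
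$$\E Ze^{-\theta Z}\gg n^{-2}\sum_{k\in Q'}\E e^{-\theta Z_k}\gg\frac{|Q|}{n^2}\,\E e^{-\theta Z}.$$
Integration in $\theta$ gives $\E e^{-Z}\le\exp(-2c'|Q|/n^2)$. Markov's inequality completes the proof.
\end{proof}

\section{Independent switches and the proof of Theorem \ref{thm:decomp}}\label{sec:decomp}

We first find independent switches that are plentiful in many sets of positions. We then discard some of them to make the rest quasirandom.

Let $j:=\lceil\sqrt n\rceil$. Let $\mathfrak Q$ be the family consisting of
\begin{itemize}
\item the sets $\{k\in\cQ:k\ni i\}$ for $i\in[N]$, and
\item all sets $\{\phi>t\}$ of size at least $n^{-1/4}|\cQ|$, where $t\in\R$ and $\phi$ is an average of $j$ product functions.
\end{itemize}
Sets of the first kind have size $\gg n^3$. There are $\exp(O(n^{3/2}))$ sets of the second kind, each of size $\gg n^{15/4}$. So for every fixed $C$,
\begin{equation}\label{eq:union}
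\sum_{Q\in\mathfrak Q}\exp\big(-\ell^{-C}|Q|/n^2\big)\ll\exp(-\sqrt n).
\end{equation}

\begin{lemma}\label{lem:cube}
On an extension of the probability space there are a $\sigma$-field $\mathcal F_0$ and an $\mathcal F_0$-measurable set $S_0\subset\cQ$ of disjoint useful intercalates of $L$ with the following properties. Given $\mathcal F_0$, the square $L$ is uniform on the $2^{|S_0|}$ squares related by switching members of $S_0$. With overwhelming probability, $L$ is sparse and
$$|S_0\cap Q|\gg\ell^{-5}|Q|/n^2\qquad\text{for all }Q\in\mathfrak Q.$$
\end{lemma}

\begin{proof}
Mark each intercalate independently with probability $\beta:=\ell^{-5}$. Say that two intercalates are \emph{close} if they share a cell or both meet a third intercalate. In a sparse square each intercalate is close to $O(\ell^4)$ others. A marked intercalate is \emph{crowded} if it is close to another marked one.

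Let $K_Q$ be the number of marked useful intercalates in $Q$. Let $\mathcal G$ be the event that Lemma \ref{lem:count}(a) holds and that, for all $Q\in\mathfrak Q$, we have $K_Q\ge c'\beta|Q|/n^2$ and at most $K_Q/100$ of these intercalates are crowded.

We claim that $\mathcal G$ has overwhelming probability. Suppose that $L$ is sparse and has $Z$ useful intercalates in $Q$. The two counts in question have means $\beta Z$ and $O(\ell^4\beta^2Z)=o(\beta Z)$. Each depends on $\tilde O(Z)$ marks, and one mark changes it by $\tilde O(1)$. The claim follows from McDiarmid's inequality, Lemma \ref{lem:count} and \eqref{eq:union}.

Call a marked intercalate \emph{isolated} if it shares no cell with another marked one. The \emph{cube} is the set of squares obtained by switching any set of isolated intercalates. All marked positions are intercalates in every square of the cube. Condition on the marked positions and on the cube. Then a square in the cube has probability proportional to
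\begin{equation}\label{eq:weight}
(1-\beta)^{\#\text{intercalates}}.
\end{equation}
With overwhelming probability, the conditional probability of $\mathcal G$ is at least $1-n^{-10}$. If it is not, put $S_0=\emptyset$; from now on assume that it is.

Call a marked intercalate $k$ \emph{free} if it is isolated and is not close to another isolated one in any square of the cube. We show that a marked $k$ which is not free is crowded with conditional probability at least $1/33$. If $k$ is not isolated, it is always crowded. Otherwise some position meets $k$ and another isolated intercalate, and becomes an intercalate for a suitable setting of the at most four switches that meet it. Imposing this setting is an at most $16$-to-one map on the cube. On $\mathcal G$ it changes the weight \eqref{eq:weight} by a factor $(1-\beta)^{O(\ell^2)}\ge1/2$. This gives the bound.

The conditional mean number of crowded useful intercalates in $Q$ is at most $(1/100+n^{-10})K_Q$. Hence at least $K_Q/2$ of the marked useful intercalates in $Q$ are free.

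Now also condition on the states of all switches that are not free. A position that meets a free switch and another isolated one is never an intercalate. So the number of intercalates is a sum of functions of single free switches, and by \eqref{eq:weight} the free switches are independent. Evaluating at a square in $\mathcal G$ shows that the odds of each are $(1-\beta)^{O(\ell^2)}$. In particular each state has probability at least $1/4$.

We may therefore sample each free switch as follows. With probability $1/2$ declare it \emph{fair} and choose its state uniformly. Otherwise choose its state from the distribution that makes the total law correct. Let $S_0$ consist of the fair useful switches in $\cQ$, and condition on $S_0$ and on all other states. Chernoff's bound and \eqref{eq:union} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
For $k\in S_0$ with symbols $s,t$, put $x_k:=\kappa|f(s)-f(t)|/2$. The two states of $k$ contribute $\pm X_k$ to $W$, relative to their mean. By Lemma \ref{lem:cube}, with overwhelming probability $S_0$ satisfies (A1) and
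\begin{equation}\label{eq:dense}
\sum_{k\in S_0\cap Q}x_k^2\ge\frac{\tau N}8\cdot\frac{|Q|}{|\cQ|}\qquad\text{for all }Q\in\mathfrak Q.
\end{equation}
If this fails, take $S=\emptyset$.

Otherwise we use the minimax argument familiar from dense model theorems \cite{G}. Let $\Phi$ be the convex hull of the product functions; note that $\Phi=-\Phi$. Then
\begin{multline*}
\min_{w\in[0,1]^{S_0}}\max_{\phi\in\Phi}\Big(\frac{\tau N}8\Av\phi-\sum_{k\in S_0} w_kx_k^2\phi(k)\Big)\\
=\max_{\phi\in\Phi}\Big(\frac{\tau N}8\Av\phi-\sum_{k\in S_0} x_k^2\phi(k)_+\Big).
\end{multline*}
Given $\phi\in\Phi$, let $\tilde\phi$ be the average of $j$ independent product functions with mean $\phi$. Then $\E|\tilde\phi(k)-\phi(k)|\le n^{-1/4}$. Since $\sum x_k^2\ll n$, some choice of $\tilde\phi$ changes the last expression by $O(n^{3/4})$. For $\tilde\phi$ the expression is at most $O(n^{3/4})$, by \eqref{eq:dense} applied to the sets $\{\tilde\phi>t\}$ and integrated over $0<t<1$.

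Take optimal weights $w$, and put each $k$ in $S$ independently with probability $w_k$. There are at most $16^n$ product functions. By Hoeffding's inequality, some outcome satisfies (A2). Fix it, as a function of $S_0$ and $(x_k)$.

Let $d_i:=\sum_{k\in S,\,k\ni i}x_k^2$. Applying (A2) to $k\mapsto\sum_{i:\,k\ni i}\psi(i)$ for a sign function $\psi$ gives $\sum_i|d_i-\tau/2|\lesssim n^{3/4}$. So only $\tilde O(n^{3/4})$ indices have $d_i<\tau/4$. For each of them, add to $S$ all members of $S_0$ that have this index. Each index belongs to at most $n$ members, so (A2) is preserved. Now (A3) holds by \eqref{eq:dense}.

Let $\mathcal F$ be generated by $\mathcal F_0$ and the states of $S_0\setminus S$, and put $A:=\E[W|\mathcal F]$. Each row and each column of $L$ is a uniform permutation. By Lemma \ref{lem:perm}(a), $\|Wy\|\ll\ell^2\|y\|$ with overwhelming probability for each fixed $y$. The same then holds for $A$, and we apply this to an orthonormal basis of $D\cV$. The other parts of (A4) hold deterministically.
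\end{proof}

\section{Stability}\label{sec:stab}

This section is deterministic. We begin with a standard estimate for \eqref{eq:pastur}; compare \cite{B} and \cite[Section 4]{OV}.

\begin{lemma}\label{lem:pastur}
Let $V$ be real symmetric, $m=m_{V,t}(z)$ and $R=(V-z-tm)^{-1}$. Then
$$t\la RR^*\ra\le1,\qquad |m|\le t^{-1/2},\qquad 1-t\Re\la R^2\ra\ge2t(\Im m)^2.$$
Moreover $(\Im m)^3$ is Lipschitz in $z$ with constant $\frac32t^{-2}$.
\end{lemma}

\begin{proof}
The imaginary part of \eqref{eq:pastur} reads $\Im m=(\Im z+t\Im m)\la RR^*\ra$. This gives the first bound, and the second follows by Cauchy--Schwarz. The third follows from $\Re\la R^2\ra=\la RR^*\ra-2\la(\Im R)^2\ra$. Finally $m'=\la R^2\ra/(1-t\la R^2\ra)$, so $|m'|\le1/(2t^2(\Im m)^2)$.
\end{proof}

In particular, the $c$-bulk has a neighborhood of fixed size that lies in the $(c/2)$-bulk. Also $1\ll\Im m_n(z)\le1$ when $\Re z$ is in the $c$-bulk and $0<\Im z\le10$.

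For the rest of the section assume condition {\bf (A)}, and define the covariance operator
$$\cS[T]:=\sum_{k\in S}X_kTX_k.$$
It preserves positive semidefiniteness, and $\cS[T]=\Pi\cS[T]\Pi$. Each matrix entry lies in the support of at most two $X_k$, so
\begin{equation}\label{eq:bessel}
\sum_{k\in S}|\tr(X_kT)|^2\ll\|T\|_2^2/n.
\end{equation}
For $\delta\ge n^{-1/4}$, we call a matrix $Y$ \emph{$\delta$-negligible} if $\sum_i|Y_{ii}|\lesssim n\delta$ and its off-diagonal part has Hilbert--Schmidt norm $\lesssim1$. Such a matrix satisfies $\|Y\|_1\lesssim n\delta$. An example is $I-\Pi$.

\begin{lemma}[The covariance operator]\label{lem:S}
\begin{enumerate}[(a)]
\item $\|\cS[T]\|\ll\min(\|T\|_{\max},\|T\|_1/n)$.
\item If $\|T\|_{\max}\lesssim1$ and $\|T\|_2\lesssim n\delta$, then $\cS[T]-\tau\la T\ra+\tau\la JT\ra J$ is $\delta$-negligible.
\item $\cS[I]\succeq\ell^{-O(1)}\Pi$.
\end{enumerate}
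\end{lemma}

\begin{proof}
(a) The absolute row and column sums of $\cS[T]$ are $O(\|T\|_{\max})$. For unit vectors $u,v,x,y$, Cauchy--Schwarz and \eqref{eq:bessel} give $\sum_k|x^TX_ku||v^TX_ky|\ll1/n$. This proves the trace norm bound for $T$ of rank one, and hence in general.

(b) By (A1), the off-diagonal entries of $\cS[T]$ are $\lesssim1/n$. Let $\Psi$ be diagonal with $\|\Psi\|\le1$. Since $p_k$ and $q_k$ have disjoint supports,
$$\tr(\Psi\cS[T])=\sum_kx_k^2\big((p_k^T\Psi p_k)(q_k^TTq_k)+(q_k^T\Psi q_k)(p_k^TTp_k)\big).$$
By (A1), the off-diagonal entries of $T$ contribute $\lesssim\frac1n\sum|T_{ij}|\ll\|T\|_2$. By (A2) and \eqref{eq:tensor}, its diagonal entries contribute $\tau\tr\big(\Psi(\la T\ra-\la JT\ra J)\big)+\tilde O(n^{3/4})$. Now take the supremum over $\Psi$.

(c) We have $\cS[I]=2\sum x_k^2(p_kp_k^T+q_kq_k^T)$. Let $Y$ be the off-diagonal part of $\cS[I]-\tau\Pi$. Its entries are $\lesssim1/n$. By (A2), \eqref{eq:pp} and (b) with $\delta=n^{-1/4}$, we have $x^TYy\lesssim n^{3/4}\|x\|_\infty\|y\|_\infty$. Taking columns of $Y$ for $x$ and $y$ gives
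$$\|Y\|^4\le\tr Y^4=\sum_{i,j}Y_{ij}\,(Ye_i)^TY(Ye_j)\lesssim n^{-1/4}.$$
The off-diagonal part of $\Pi$ is $\Pi-(1-\frac1n)I$, which is nonnegative on $\cV^\perp$. The diagonal entries of $\cS[I]$ are $\gtrsim1$ by (A3). This proves (c).
\end{proof}

We now introduce the approximation to the resolvent of $W$ given $\mathcal F$:
\begin{equation}\label{eq:ref}
m_*:=m_{A,\tau}(z),\qquad\omega:=z+\tau m_*,\qquad R:=(A-\omega)^{-1},\qquad\Sigma:=\cS[R].
\end{equation}

\begin{lemma}\label{lem:ref}
Suppose that $\Re z$ is in the $c$-bulk, $0<\Im z\le10$ and $\Im\omega\gtrsim1$. Then $\Im m_*\gtrsim1$, the matrix $\Sigma-\tau m_*$ is $n^{-1/4}$-negligible, and
$$\Im\Sigma\succeq\sigma\Pi\quad\text{for some }1\ge\sigma\gtrsim1,\qquad\|(A-z-\Sigma)^{-1}\|\lesssim1.$$
\end{lemma}

\begin{proof}
We have $|\omega|\ll1$ and $\|R\|\lesssim1$. Also $\la JR\ra=0$, since $J$ anticommutes with $A$ and $\tr J=0$. So the claim about $\Sigma-\tau m_*$ follows from Lemma \ref{lem:S}(b).

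Let $P$ be the spectral projection of $A$ onto $\{|x|>h\}$. By (A4) it has rank $O(n/h^2)$, so $\|\cS[P]\|\ll h^{-2}$. Moreover $\Im R\succeq\Im\omega\,(h+|\omega|)^{-2}(I-P)$. Take $h$ to be a large power of $\ell$. Then $\Im m_*\gtrsim1$, and Lemma \ref{lem:S}(c) gives the lower bound on $\Im\Sigma=\cS[\Im R]$.

Let $T:=A-z-\Sigma$, and suppose that $\|Tx\|=\theta\le1$ for a unit vector $x$. Write $u=\Pi x$ and $v=x-u$. The imaginary part of $x^*Tx$ gives $\sigma\|u\|^2\le\theta$. Put $y:=Tv=(D-z)v$. Then $\|y\|\ge c\|v\|$, and $\|T^*y\|\lesssim1$ by (A4). Therefore
$$c^2\|v\|^2\le\|y\|^2=y^*Tx-(T^*y)^*u\lesssim\theta^{1/2}.$$
Since $\|u\|^2+\|v\|^2=1$, we conclude that $\theta\gtrsim1$.
\end{proof}

\section{The local law and the proof of Theorem \ref{thm:local}}\label{sec:esd}

The proof has two parts. The switches control the resolvent on small scales in terms of the random function $m_*$. The symmetry between the symbols then identifies $m_*$.

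\subsection{A local law for the switches}

The perturbation $B$ below will be needed in Section \ref{sec:compare}.

\begin{proposition}\label{prop:flow}
Let $A$ and $(X_k)$ be deterministic and satisfy condition {\bf (A)}. Let $X=\sum\xi_kX_k$ with independent uniform signs. Fix $0<\eps\le1/2$ and put $\delta:=n^{-\eps/4}$. Let $B$ be deterministic and real symmetric, with $\|B\|\le n^{-1/4}$ and $\|B\|_2\le1/\delta$. Suppose that $z$ is as in Lemma \ref{lem:ref} and $\eta:=\Im z\ge n^{-1+\eps}$. Then, with overwhelming probability, $G:=(A+B+X-z)^{-1}$ satisfies
$$\max_{x,y\in\cB}|x^TGy|\lesssim1,\qquad\la G\ra-m_*\lesssim\delta.$$
\end{proposition}

\begin{proof}
Put $t_0:=n^{-10}$. For $t_0\le t\le1$, let $\xi_k(t)$ be independent uniform signs, each flipping at rate $1/(4t)$, and let $X(t):=\sum\xi_k(t)X_k$. Then $\sqrt tX(t)$ is a martingale, and $X(1)$ has the law of $X$. Set
$$\eta_t:=\tfrac12\big(\eta+\sigma(1-t)\big),\qquad\text{so that}\quad\int_0^1\frac{dt}{\eta_t}\lesssim1,\quad\int_0^1\frac{dt}{\eta_t^2}\lesssim\frac1\eta.$$
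For $\Im w\ge-\eta_t$ define
$$G_t(w):=\big(A+B+\sqrt tX(t)-z-w\Pi-(1-t)\Sigma\big)^{-1}.$$
The imaginary part of $z+w\Pi+(1-t)\Sigma$ is at least $\eta/2$, and also at least $\eta_t\Pi$. Our aim is to estimate $G_1(0)$. We follow $G_t:=G_t(w_t)$ along solutions of
\begin{equation}\label{eq:char}
\dot w_t=-\tau\big(\la G_t(w_t)\ra-m_*\big).
\end{equation}

\emph{Step 1: a fixed initial value.} Fix $w_{t_0}$ with $|w_{t_0}|\le\delta^{3/4}$. By Lemma \ref{lem:ref}, $\|G_{t_0}\|\lesssim1$, and $G_{t_0}^{-1}-R^{-1}+w_{t_0}$ has trace norm $\lesssim n\delta$. Hence
\begin{equation}\label{eq:init}
\|G_{t_0}-R\|_1\lesssim n\delta^{3/4},\qquad\la G_{t_0}\ra=m_*+w_{t_0}\la R^2\ra+\tilde O(\delta).
\end{equation}
Let $\Delta_t:=\max_{x,y\in\cB}|x^T(G_t-G_{t_0})y|$. Stop the process when $\Delta_t\ge\delta^{1/2}$ or $\Im w_t=-\eta_t$.

Before the stopping time we have $|w_t|\ll\delta^{1/2}$ and $x^TG_ty\lesssim1$ for $x,y\in\cB$. Note that $G_t$ is complex symmetric and that $\eta_t\|\Pi G_tx\|^2\le\Im(x^*G_tx)$ for all $x$. It follows that
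\begin{equation}\label{eq:ward}
\max_{x\in\cB}\|G_tx\|^2\lesssim\frac1{\eta_t},\qquad\|G_t\|\lesssim\frac1{\eta_t},\qquad\|G_t\|_2\lesssim\sqrt{\frac n{\eta_t}}\ll n\delta^2.
\end{equation}

We also have $\la JG_t\ra\lesssim\delta$. This needs proof only in the bipartite model. Write $G_t^{-1}=A+\sqrt tX(t)-\omega_t+F$, where $\omega_t:=z+w_t+(1-t)\tau m_*$. Then $F-B$ is $\delta$-negligible. Taking the anticommutator with $J$ and using \eqref{eq:ward}, we find
$$2\omega_t\la JG_t\ra=\la(JF+FJ)G_t\ra\lesssim\delta.$$
Here $|\omega_t|\gtrsim1$. Indeed, this follows from $|z|\ge c$ if $1-t\le c/2$, and from $\Im\omega\gtrsim1$ otherwise.

A flip of $\xi_k$ adds $V_k:=-2\sqrt t\,\xi_kX_k$ to $G_t^{-1}$. By the resolvent expansion it changes $G_t$ by
$$G_t(-V_k+V_kG_tV_k+U_k)G_t,$$
where $U_k$ is supported on the four indices of $k$ and $\|U_k\|\lesssim(t/n)^{3/2}$. In the compensator, the terms linear in $V_k$ cancel the drift coming from the factor $\sqrt t$. The quadratic terms sum to $\cS[G_t]$. Using \eqref{eq:char}, we obtain
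\begin{equation}\label{eq:ito}
G_t-G_{t_0}=\mathcal M_t+\int_{t_0}^tG_s(Y_s+U_s')G_s\,ds,
\end{equation}
where $\mathcal M$ is a martingale, $U_s':=\frac1{4s}\sum_kU_k$ has norm $\lesssim n^{-1/2}$, and
$$Y_s:=\cS[G_s-R]-\tau\la G_s-R\ra\Pi.$$

For $x,y\in\cB$, the jumps of $x^T\mathcal My$ are $\lesssim n^{-1/2}$. By \eqref{eq:bessel} and \eqref{eq:ward}, its predictable variation grows at rate
$$\lesssim\frac1n\|G_tx\|^2\|G_ty\|^2+\frac1n\|G_tx\|^2\lesssim\frac1{n\eta_t^2},$$
where the second term accounts for the higher order part of the jumps. The total variation is thus $\lesssim1/(n\eta)\le\delta^4$. By Freedman's inequality, outside an event of probability $\exp(-n^{\eps/4})$, we have $|x^T\mathcal M_ty|\le\delta$ for all $x,y\in\cB$ up to the stopping time.

We bound the integral in \eqref{eq:ito} twice, first in trace norm. By Lemma \ref{lem:S}(b) and the bound on $\la JG_s\ra$, the matrix $Y_s$ is $\delta$-negligible. Splitting off its diagonal and using \eqref{eq:ward} gives
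$$\|G_s(Y_s+U_s')G_s\|_1\lesssim\sum_i|(Y_s)_{ii}|\,\|G_se_i\|^2+\|G_s\|\|G_s\|_2+\frac{\|G_s\|_2^2}{\sqrt n}\lesssim\frac{n\delta}{\eta_s}.$$
So $G_t-G_{t_0}$ is the sum of a matrix with entries at most $\delta$ and a matrix with trace norm $\lesssim n\delta$. In particular,
\begin{equation}\label{eq:trace}
\la G_t\ra=m_*+w_{t_0}\la R^2\ra+\tilde O(\delta).
\end{equation}
Lemma \ref{lem:S}(a) and \eqref{eq:init} now give the operator norm bound $\|Y_t\|\lesssim\delta^{3/4}$. Returning to \eqref{eq:ito} and using \eqref{eq:ward} once more, we get
\begin{equation}\label{eq:entries}
\Delta_t\lesssim\delta+\delta^{3/4}\int_0^1\frac{ds}{\eta_s}\lesssim\delta^{3/4}.
\end{equation}
Thus $\Delta_t$ never reaches $\delta^{1/2}$. The estimates \eqref{eq:ward}, \eqref{eq:trace} and \eqref{eq:entries} hold for as long as $\Im w_t>-\eta_t$.

\emph{Step 2: all initial values.} Apply Step 1 to a net of the disc $|w_{t_0}|\le\delta^{3/4}$ with mesh $\exp(-\ell^{C})$, where $C$ is a large constant. The union bound leaves an event of overwhelming probability, on which we work from now on.

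Within distance $n^{-10}$ of one of these solutions, \eqref{eq:ward} shows that the right side of \eqref{eq:char} is Lipschitz in $w$ with constant $\lesssim1/\eta_t$. Consider any solution on an interval $[t_0,T]$ such that
\begin{equation}\label{eq:safe}
|w_{t_0}|\le\delta^{3/4},\qquad\Im w_t\ge-\eta_t/2\quad(t_0\le t\le T).
\end{equation}
By Gronwall's inequality, if $C$ is large, it stays within $n^{-10}$ of the solution started at the nearest point of the net. In particular the latter is not stopped before $T$. So \eqref{eq:trace} and \eqref{eq:entries} hold for every solution satisfying \eqref{eq:safe}.

\emph{Step 3: reaching $w_1=0$.} Consider the set of $T\in[t_0,1]$ for which some solution satisfies \eqref{eq:safe} and $w_T=0$. It is closed and contains $t_0$. For such a solution, integrating \eqref{eq:char} and using \eqref{eq:trace} gives
$$w_{t_0}\big(1-(T-t_0)\tau\la R^2\ra\big)\lesssim\delta.$$
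By Lemmas \ref{lem:pastur} and \ref{lem:ref}, the factor in parentheses has real part $\gtrsim1$. Hence $w_{t_0}\lesssim\delta$ and $\dot w_t\lesssim\delta$, and so $w_t\lesssim\delta(1-t)$. Both inequalities in \eqref{eq:safe} are therefore strict. Solutions of \eqref{eq:char} depend continuously on their terminal data, so the set is also open. It thus contains $T=1$, and the proposition follows from \eqref{eq:trace} and \eqref{eq:entries}.
\end{proof}

\subsection{Identification of the density}

We return to the Latin square and write $G(z):=(W-z)^{-1}$.

\begin{lemma}[Global law]\label{lem:global}
If $|z|\ll1$ and $\Im z\gtrsim1$, then $\la G(z)\ra-m_n(z)\lesssim n^{-1/5}$ with overwhelming probability.
\end{lemma}

\begin{proof}
Let $P_s$ be the permutation matrix of the cells containing the symbol $s$. Let $B_s$ be $P_s+P_s^T$ in the symmetric model, and the block matrix with off-diagonal blocks $P_s,P_s^T$ in the bipartite model. Then $W=D+\kappa\sum_sf(s)B_s$. We first show that, with overwhelming probability,
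\begin{equation}\label{eq:mix}
\sup_{\|U\|,\|V\|\le1}\Big|\kappa^2\sum_s\la UB_sVB_s\ra-\la U\ra\la V\ra+\la JU\ra\la JV\ra\Big|\ll n^{-1/5}.
\end{equation}

Let $j=\lceil\sqrt n\rceil$. Let $\Theta$ be the same supremum with $\sum_s$ replaced by $\frac nj\sum_{s\le j}$. Suppose for the moment that $P_1,\dots,P_j$ are independent and uniform. For $\|Y\|\le1$, Schur's orthogonality relations show that $\E P_1YP_1^T-\frac1n(\tr Y)I$ and $\E P_1YP_1$ have trace norm $O(1)$. Use this together with \eqref{eq:tensor}, and apply the matrix Hoeffding inequality to the maps $V\mapsto B_sVB_s$ on Hilbert--Schmidt space. The result is $\E\Theta\ll\sqrt{\ell/j}$. A transposition in one $P_s$ changes $\Theta$ by $O(1/(jn))$. By Azuma's inequality,
$$\P(\Theta>n^{-1/5})\le\exp(-c'n^{11/10}).$$

We transfer this bound to $L$ by a comparison going back to \cite{MW}. Build a Latin square one symbol at a time. By Lemma \ref{lem:perm}(c) and Stirling's formula, any given value of $(P_1,\dots,P_j)$ has probability at most
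$$\frac{\prod_{d\le n-j}(d!)^{n/d}}{\prod_{d\le n}n!(d/n)^n}\le(n!)^{-j}\exp(O(n\ell^2)).$$
So $\Theta\le n^{-1/5}$ with overwhelming probability for $L$ as well. The same holds for any set of $j$ symbols. Averaging over the $n$ cyclic intervals of $j$ symbols proves \eqref{eq:mix}.

The law of $W$ is unchanged if $f(s)$ is replaced by $f_s:=f(\pi(s))$, where $\pi$ is an independent uniform permutation. Fix $L$ satisfying \eqref{eq:mix}, and take expectations over $\pi$ only. Let $G^{st}$ be the resolvent after exchanging $f_s$ and $f_t$. In operator norm,
$$G^{st}-G=\kappa(f_s-f_t)G(B_s-B_t)G+\tilde O(1/n).$$
The $P_s$ have disjoint supports, so $\sum_s|\la G^2B_s\ra|^2\lesssim1$. By Lemma \ref{lem:perm}(b), $\la G\ra$ lies within $\tilde O(n^{-1/2})$ of $\mu:=\E\la G\ra$ with overwhelming probability.

Since $\sum_tf_t=0$, exchangeability gives
$$\E f_sG=\frac1{2n}\sum_t\E(f_s-f_t)(G-G^{st})=-\kappa\,\E\,G\Big(B_s-\frac1n\sum_tB_t\Big)G+\tilde O(1/n).$$
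In the last step we replaced $(f_s-f_t)^2$ by its mean $2+O(1/n)$. This is allowed because prescribing $\pi(s)$ and $\pi(t)$ takes at most two transpositions, which change $G$ by $\tilde O(n^{-1/2})$.

The matrix $\frac1n\sum_tB_t$ has rank and norm at most two. Multiply the last display by $\kappa B_s$, sum over $s$, and use \eqref{eq:mix} and $\la JG\ra=0$. For deterministic $U$ with $\|U\|\lesssim1$ we obtain
$$\E\la U(W-D)G\ra=-\mu\,\E\la UG\ra+\tilde O(n^{-1/5}).$$
Take $U=(D-z-\mu)^{-1}$. Then $\mu=\la U\ra+\zeta$ with $\zeta\lesssim n^{-1/5}$. By uniqueness in \eqref{eq:pastur}, $\la U\ra=m_n(z+\zeta)$, which equals $m_n(z)+\tilde O(n^{-1/5})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We may assume $\eps\le1/2$. Use the decomposition of Theorem \ref{thm:decomp}, and let $\Re z$ range over the $(c/2)$-bulk. Estimates that hold with overwhelming probability for each $z$ hold for all $z$ at once, by a net of polynomial size.

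If $\ell^{-13}\le\Im z\le10$, then $\Im\omega\gtrsim1$. So Proposition \ref{prop:flow} applies conditionally on $\mathcal F$. Together with Lemma \ref{lem:global} it gives $m_*(z)=m_n(z)+o(1)$. By Lemma \ref{lem:pastur}, the functions $(\Im m_*)^3$ and $(\Im m_n)^3$ are $O(\ell^{12})$-Lipschitz. Hence, with overwhelming probability,
\begin{equation}\label{eq:ident}
\Im m_*(z)=\Im m_n(z)+o(1)\quad\text{for $\Re z$ in the $(c/2)$-bulk and }0<\Im z\le10.
\end{equation}

In particular $\Im\omega\gg\tau$ throughout this region, and Proposition \ref{prop:flow} applies down to $\Im z=n^{-1+\eps/2}$. It gives $\Im\la G(z)\ra=\Im m_n(z)+o(1)$ and $G_{ii}(z)\lesssim1$. The first estimate implies (a), by approximating the indicator of $I$ from above and below by Poisson integrals at height $n^{-1+\eps/2}$. The second implies (b), since $u(i)^2\le\eta\Im G_{ii}(\lambda+\sqrt{-1}\eta)$ for a unit eigenvector $u$ with eigenvalue $\lambda$.
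\end{proof}

\section{The comparison theorem and the proof of Theorem \ref{thm:main}}\label{sec:compare}

Condition on $\mathcal F$, and assume that condition {\bf (A)} and \eqref{eq:ident} hold. All statistics considered here are bounded by a power of $n$, so the complement of an event of overwhelming probability can be ignored. Let $X:=\sum\xi_kX_k$, let $\Gamma$ be an independent GOE matrix, and put
$$W(u):=A+\sqrt{1-u}\,X+\sqrt{u\tau}\,\Gamma.$$
Then $W(0)=W$. For $u\le n^{-1/4}$, the matrices $\sqrt{1-u}\,X_k$ still satisfy condition {\bf (A)}.

\begin{theorem}[Comparison]\label{thm:compare}
For each $r\ge1$ and each sufficiently small $\eps>0$ the following holds. Let $\varphi_1,\dots,\varphi_r$ be smooth and compactly supported, and let $E$ be in the $c$-bulk. Then
$$\E\prod_{i=1}^r\tr\varphi_i\big(N\rho_n(E)(W(u)-E)\big)$$
changes by $o(1)$ between $u=0$ and $u=u_1:=n^{-1+\eps}$.
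\end{theorem}

\begin{proof}
Implied constants in exponents depend only on $r$. Let $0\le u\le u_1$, and let $G(z)$ now denote the resolvent of $W(u)$. Apply Proposition \ref{prop:flow} conditionally on $\Gamma$, with $B=\sqrt{u\tau}\,\Gamma$ and with $4\eps$ in place of $\eps$. With overwhelming probability,
\begin{equation}\label{eq:mass}
x^T\mathbf 1_{[E-\eta,E+\eta]}(W(u))\,x\lesssim\eta\qquad(x\in\cB,\ \eta\ge n^{-1+4\eps}).
\end{equation}

\emph{Reduction to resolvents.} Convolution with a Poisson kernel of width $y=n^{-10r\eps}$ changes $\varphi_i(x)$ by $O(y/(1+x^2))$. By \eqref{eq:mass}, this changes the product by $O(yn^{5r\eps})=o(1)$. It therefore suffices to compare the expectations of
$$F(W(u)):=\prod_{i=1}^r\la G(z_i)\ra,\qquad z_i=E+O(1/n),\quad|\Im z_i|\ge n^{-1-O(\eps)}.$$
Let $P$ and $Q$ denote any of the matrices $G(z_i)$ and $G(z_i)^2/N$. By \eqref{eq:mass},
\begin{equation}\label{eq:P}
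\max_{x\in\cB}x^T|P|x\le n^{O(\eps)},\qquad\|P\|\le\|P\|_1\le n^{1+O(\eps)}.
\end{equation}

\emph{The derivative in $u$.} The entries of $P$ are at most $n^{O(\eps)}$. By the resolvent expansion, this remains true when one $\xi_k$ is replaced by any number in $[-1,1]$. So the third derivative of $F$ in the direction $X_k$ is $O(n^{-3/2+O(\eps)})$ on that segment. Taylor expansion in each $\xi_k$, and Gaussian integration by parts in $\Gamma$, give
\begin{equation}\label{eq:deriv}
\frac{d}{du}\E F=\frac12\E\Big(\tau F''[\Gamma',\Gamma']-\sum_{k\in S}F''[X_k,X_k]\Big)+O(n^{1/2+O(\eps)}).
\end{equation}
Here $F''$ is evaluated at $W(u)$, and $\Gamma'$ is another independent GOE matrix.

The quadratic form $F''[Y,Y]$ is a sum of $O(r^2)$ terms with coefficients of size $n^{O(\eps)}$. Each has one of the forms
$$\mathfrak q(Y)=\tr(PYQY)\ \text{ with }Q=G(z_i),\qquad\mathfrak q(Y)=\tr(PY)\tr(QY).$$
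We claim that for each of them
\begin{equation}\label{eq:match}
\sum_{k\in S}\mathfrak q(X_k)=\tau\,\E_{\Gamma'}\mathfrak q(\Gamma')+O(n^{3/4+O(\eps)}).
\end{equation}
Given this, the right side of \eqref{eq:deriv} is $O(n^{3/4+O(\eps)})$. Its integral over $[0,u_1]$ is $o(1)$ for small $\eps$, which proves the theorem.

\emph{Proof of \eqref{eq:match}.} For $Y=pq^T+qp^T$, the two forms equal $\mathfrak a+\mathfrak b$ and $2\mathfrak b$, where
$$\mathfrak a:=(p^TPp)(q^TQq)+(q^TPq)(p^TQp),\qquad\mathfrak b:=2(p^TPq)(p^TQq).$$
Write $P=\sum\beta_iu_iu_i^T$ in a real orthonormal eigenbasis. Put $g:=\sum\sqrt{\beta_i}\,\gamma_iu_i$, with independent standard real Gaussians $\gamma_i$. Then $P=\E\,gg^T$, and $\E\|g\|_\infty^2\le n^{O(\eps)}$ by \eqref{eq:P}. Represent $Q$ in the same way by an independent vector. This expresses $\mathfrak a$ and $\mathfrak b$ as expectations of sums of products $\phi_1(a)\phi_2(a')\phi_3(b)\phi_4(b')$. By (A2),
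$$\sum_{k\in S}\mathfrak q(X_k)=\frac{\tau N}8\,\E_{p,q}\,\mathfrak q(pq^T+qp^T)+O(n^{3/4+O(\eps)}).$$

We evaluate this expectation using \eqref{eq:pp} and \eqref{eq:tensor}. The terms containing $v_1$ or $v_2$ are controlled by \eqref{eq:P} and $\|Pv_i\|^2\le\|P\|\,v_i^T|P|v_i$. We find
\begin{align*}
\tfrac N8\E_{p,q}\,\mathfrak a&=\tfrac1N\big(\tr P\tr Q-\tr(JP)\tr(JQ)\big)+O(n^{O(\eps)}),\\
\tfrac N8\E_{p,q}\,\mathfrak b&=\tfrac1N\big(\tr(PQ)-\tr(JPJQ)\big)+O(n^{O(\eps)}).
\end{align*}
For the GOE, the two forms have means $\frac1N(\tr P\tr Q+\tr(PQ))$ and $\frac2N\tr(PQ)$. So only the terms containing $J$ remain, and these occur only in the bipartite model.

Let $\Xi:=JW(u)+W(u)J=JB+BJ$, so that $\|\Xi\|\ll n^{-1/4}$. We have the identities
\begin{align*}
2z\tr(JG(z))&=\tr(\Xi G(z)),\\
(z+z')G(z)JG(z')&=G(z)\Xi G(z')-G(z)J-JG(z').
\end{align*}
Since $|E|\ge c$, they and \eqref{eq:P} give $\tr(JG(z_i))\ll n^{3/4+O(\eps)}$ and $\|PJQ\|_1\ll n^{7/4+O(\eps)}$. This proves \eqref{eq:match}.
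\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\eps$ so small that Theorem \ref{thm:compare} applies for all $r\le k$. Write $W(u_1)=V+\sqrt t\,\Gamma$, where $V:=A+\sqrt{1-u_1}\,X$ and $t:=u_1\tau$. Put $g:=n^{-1+\eps/2}$, $h:=n^{-1/10}$ and $s_V(z):=\la(V-z)^{-1}\ra$. By Proposition \ref{prop:flow} and \eqref{eq:ident}, with overwhelming probability
\begin{equation}\label{eq:V}
\Im s_V(z)=\Im m_n(z)+o(1)\qquad(|\Re z-E|\le h,\ g\le\Im z\le10).
\end{equation}
So Theorem \ref{thm:LSY} applies conditionally on $V$.

We check that it gives the right density. Let $z=E+\sqrt{-1}\eta$ with $0<\eta\le t$, and put $\zeta:=z+t\,m_{V,t}(z)$. Then $m_{V,t}(z)=s_V(\zeta)$. By Lemma \ref{lem:pastur}, $|\zeta-z|\le\sqrt t$ and $\Im s_V(\zeta)/\Im\zeta\le1/t$. The ratio on the left decreases along vertical lines, and by \eqref{eq:V} it is $\gg1/g$ at height $g$. Hence $\Im\zeta\ge g$. Letting $\eta\to0$ and using \eqref{eq:V} gives $\frac1\pi\Im m_{V,t}(E)=\rho_n(E)+o(1)$.

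The conclusion of Theorem \ref{thm:main} therefore holds for $W(u_1)$. If $\varphi$ is a product of smooth functions of one variable, inclusion--exclusion expresses \eqref{eq:corr} through the moments in Theorem \ref{thm:compare}. So the conclusion holds for $W=W(0)$ and such $\varphi$. Uniform approximation extends it to all continuous compactly supported $\varphi$. The estimates are uniform over the values of $A$ and $(X_k)$ under consideration, so we may finally remove the conditioning on $\mathcal F$.
\end{proof}

\end{document}
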